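# Agnostic Learning of Halfspaces under Log-Concave Marginals with Gaussian Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Halfspaces over a $d$-dimensional Gaussian can be agnostically learned to excess error $\varepsilon$ in time $d^{\tilde O(1/\varepsilon^2)}$, and this exponent is essentially optimal for statistical query algorithms. Kalai et al. (2008) showed that polynomial time for fixed $\varepsilon$ is possible under *every* log-concave distribution. The known exponents in that generality are exponential in $1/\varepsilon$, and their method, polynomial regression, cannot avoid an exponential loss. We give an algorithm that runs in time $d^{\tilde O(1/\varepsilon^2)}$ under every unknown log-concave distribution, and in time $d^{\tilde O(m^3/\varepsilon^2)}$ for arbitrary functions of $m$ halfspaces. It rests on a structural theorem proved with the Gaussian-*smoothed score*: every isotropic log-concave vector is within $\delta$, in every direction, of a $\mathrm{polylog}(1/\delta)$-subgaussian vector.

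## 1 Introduction

Learning a halfspace from noisy labels is a basic problem of learning theory. In the agnostic model we see i.i.d. pairs $(X,Y)\in\mathbb R^d\times\{\pm1\}$ and assume nothing about the labels. The goal is a classifier with error at most $\mathrm{opt}+\varepsilon$, where $\mathrm{opt}$ is the error of the best halfspace. For Gaussian $X$, polynomial regression of degree $\tilde O(1/\varepsilon^2)$ succeeds (Kalai et al., 2008; Diakonikolas et al., 2010), and statistical query algorithms require complexity $d^{\Omega(1/\varepsilon^2)}$ (Diakonikolas et al., 2021).

The standard nonparametric assumption is that $X$ is log-concave. Polynomial regression still works under this assumption, but the known degree bounds are exponential in $1/\varepsilon$ (Kane et al., 2013).

The Laplace distribution shows why. Its tails are just light enough for polynomials to be dense, and the approximation error decays only logarithmically in the degree (Freud et al., 1978; Nevai and Totik, 1986; Bizeul and Klartag, 2025). Approximating the sign function then takes degree $\exp(\varepsilon^{-\Omega(1)})$. For a product of Laplace distributions there is an easy remedy: clip each coordinate before running the regression. A general log-concave distribution has no distinguished coordinates to clip. Clipping the norm does not help either, since a typical point has norm about $\sqrt d$ while the harmful tails lie at dimension-free scales.

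Is time $d^{\mathrm{poly}(1/\varepsilon)}$ achievable for all log-concave distributions? To our knowledge this has been open since the work of Kalai et al. We show that it is achievable, with the Gaussian exponent up to logarithmic factors.

**The smoothed score.** Our substitute for clipping comes from finite-sample location estimation (Gupta et al., 2022, 2023). Let $X_r=X+rZ$, where $Z$ is an independent standard Gaussian. Write $f_r$ for the density of $X_r$, $s_r=\nabla\log f_r$ for its score, and $\mathcal I_r=\mathbb E[s_r(X_r)s_r(X_r)^\top]$ for the smoothed Fisher information. Tweedie's formula gives

$$r^2s_r(X_r)=-r\,\mathbb E[Z\mid X_r]=\mathbb E[X\mid X_r]-X_r. \tag{1}$$

Thus the smoothed score is subgaussian however heavy the tails of $X$ are. Gupta, Lee and Price (2023) use this at a small radius, to estimate the center of an unknown symmetric distribution. We use it at a large radius, to build the features

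$$S_r(x):=-r^2\,\mathbb E_Z[s_r(x+rZ)].$$

For the Laplace density $\frac12e^{-|x|}$, the map $S_r$ is a soft clipping at level $r^2$. Its definition needs no choice of coordinates.

**Our result.** Let $\mathcal C_m$ be the class of all Boolean functions of $m$ halfspaces, not necessarily through the origin. Let $\mathrm{opt}=\inf_{f\in\mathcal C_m}\Pr[f(X)\ne Y]$.

**Theorem 1.** *There are a universal constant $C$ and an algorithm with the following guarantee. Let $d\ge2$, $m\ge1$ and $\varepsilon,\beta\in(0,1/2)$. Let $(X,Y)$ have any distribution on $\mathbb R^d\times\{\pm1\}$ such that $X$ is log-concave. With probability $1-\beta$, the algorithm outputs a classifier $h$ with*

$$\Pr[h(X)\ne Y]\le\mathrm{opt}+\varepsilon .$$

*Its sample size, its running time and the time to evaluate $h$ are at most*

$$d^{\,C(m^3/\varepsilon^2)\log^C(em/\varepsilon)}\cdot\log^2(e/\beta).$$

The Gaussian is log-concave, so for $m=1$ the exponent matches the statistical query lower bound up to $\mathrm{polylog}(1/\varepsilon)$. The algorithm is told nothing about the law of $X$. Like polynomial regression, it is improper. We do not claim that the dependence on $m$ is optimal.

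Call an integrable random vector $U$ **$K$-dominated** if $\mathbb E\varphi(U)\le\mathbb E\varphi(KG)$ for every convex $\varphi$, where $G$ is a standard Gaussian. Such a vector is $K$-subgaussian. Theorem 1 follows from a statement about log-concave measures alone.

**Theorem 2.** *Let $X\in\mathbb R^d$ be isotropic and log-concave, and let $\delta\in(0,1)$. There is a map $\psi:\mathbb R^d\to\mathbb R^d$ such that $\psi(X)$ is $K$-dominated, with $K=C\log^C(e/\delta)$ for a universal constant $C$, and*

$$\mathbb E\langle v,X-\psi(X)\rangle^2\le\delta^2\qquad\text{for every unit vector }v.$$

Neither bound depends on $d$. The algorithm learns a map with similar properties from unlabeled samples, and then runs polynomial regression on its output.

## 2 Related Work

Kalai et al. (2008) introduced $L_1$ polynomial regression and applied it to log-concave distributions. Kane et al. (2013) gave explicit degrees for functions of halfspaces, exponential in $\mathrm{poly}(1/\varepsilon)$ for fixed $m$. Degree $\mathrm{poly}(1/\varepsilon)$ is known for tails of the form $\exp(-t^{1+c})$ with fixed $c>0$ (Gollakota et al., 2023; Chandrasekaran et al., 2024), which excludes the Laplace distribution. Koehler and Wu (2025) give approximation rates under more general tail conditions, and Bun and Steinke (2015) show that polynomials fail altogether for tails slightly heavier than exponential. All these works concern polynomials in $x$.

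The closest use of other features that we know is by Blais et al. (2010), who apply functions to the individual coordinates of a product distribution. If error $O(\mathrm{opt})+\varepsilon$ is acceptable, homogeneous halfspaces can be learned under isotropic log-concave distributions in fully polynomial time (Awasthi et al., 2017).

Our proof of Theorem 2 uses stochastic localization (Eldan, 2013; Lee and Vempala, 2017). Eldan and Lehec (2014) used it to compare log-concave vectors with Gaussians in convex order, at a dimension-dependent cost, and we borrow their martingale comparison. The deep input is an eigenvalue estimate of Guan (2024), in the form given by Klartag and Lehec (2025). We do not use the Kannan–Lovász–Simonovits (KLS) conjecture.

To learn the features we use the semidefinite relaxation of directional moments from Hopkins and Li (2018) and Kothari et al. (2018). Diakonikolas et al. (2025) showed that it certifies the moments of every subgaussian distribution, also by a comparison with the Gaussian. Storozhenko (2026) obtained dimension-free certificates for log-concave distributions. Those certify the subexponential moments of $X$ itself, and so do not lower the degree that regression needs.

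## 3 Proof Sketch

Suppose we had the map $\psi$ of Theorem 2. Projections of $X$ have bounded density, so a halfspace can be replaced by a smooth step of width $\varepsilon$. With $\delta\approx\varepsilon^2$, evaluating this step at $\psi(X)$ instead of $X$ changes little. Since $\psi(X)$ is $K$-subgaussian, the step is then close to its Taylor polynomial of degree $O(K^2/\varepsilon^2)$. It remains to construct $\psi$ and to learn it.

**Background: known distribution case.** The first candidate is $S_r$. By (1),

$$S_r(X)=r\,\mathbb E\big[\mathbb E[Z\mid X_r]\,\big|\,X\big],\qquad X-S_r(X)=\mathbb E\big[\mathbb E[X\mid X_r]\,\big|\,X\big]. \tag{2}$$

The first identity and Jensen's inequality show that $S_r(X)$ is $r$-dominated. For isotropic $X$, the second bounds the covariance of the error by

$$\mathrm{Cov}\big(\mathbb E[X\mid X_r]\big)=(1-r^2)I+r^4\,\mathcal I_r .$$

At the Cramér–Rao value $\mathcal I_r=I/(1+r^2)$, this equals $I/(1+r^2)$. So $S_r$ is accurate when the smoothed Fisher information is close to its minimum.

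This leaves two difficulties. First, error $1/r$ would force $K\approx1/\delta$. We add a correction to $S_r$ that makes the error $\exp(-r^{\Omega(1)})$. Second, the estimate behind this correction controls only the error *averaged* over directions. We apply it to marginals of geometrically growing dimension. The resulting pieces can be made jointly dominated, because a small block carries little information about a much larger one. A minimax argument then handles every direction at once.

**Our setting: unknown distribution case.** We cannot estimate $s_r$ accurately in high dimension, and we do not need to. Regression uses only two facts about the features: they are close to $X$, and their $k$-th moments are small. Both conditions are convex in the map. We therefore play a game in which one player proposes directions that violate the conditions, and the other responds with the best feature vector for each $x$. Theorem 2 bounds the value of this game, and the average response is our feature map.

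**Comparison to Gupta et al. (2023).** That work learns a surrogate for the smoothed score, verifies the few moment conditions that its final step needs, and runs that step on fresh samples. We follow the same plan. Its surrogate comes from a one-dimensional kernel density estimate, whereas ours comes from convex duality.

Under a Poincaré inequality, the smoothed score alone gives the construction. We include the short proof for illustration; it is not used later.

**Proposition 3.** *Let $X$ have mean zero and satisfy $\mathrm{Var}\,g(X)\le r^2\,\mathbb E|\nabla g(X)|^2$ for all smooth $g$. For each integer $J\ge1$ there is a $Jr$-dominated $\psi(X)$ with $\mathbb E\langle v,X-\psi(X)\rangle^2\le4^{-J}r^2$ for all unit $v$.*

*Proof.* For bounded $g$, let $Qg(x)=\mathbb Eg(x+rZ)$. Then $r\nabla Qg(x)=\mathbb E[Zg(x+rZ)]$, so Bessel's inequality gives $r^2|\nabla Qg(x)|^2\le\mathrm{Var}_Z\,g(x+rZ)$. Hence

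$$\mathrm{Var}\,Qg(X)\le\mathbb E\,\mathrm{Var}(g(X_r)\mid X)=\mathrm{Var}\,g(X_r)-\mathrm{Var}\,Qg(X).$$

So the Markov operator $P=QQ^*$ has norm at most $1/2$ on mean-zero functions of $X$. By (2), $S_r=\mathrm{id}-P\,\mathrm{id}$. Put

$$\psi=\sum_{j<J}P^jS_r=\mathrm{id}-P^J\mathrm{id}.$$

Each summand is a conditional expectation of a copy of $S_r(X)$, so the sum is $Jr$-dominated by Lemma 9. The error bound follows from $\mathrm{Var}\langle v,X\rangle\le r^2$. ∎

## 4 Key Steps in Proof

This section states the lemmas and algorithms. Complete proofs are in the appendices.

**Notation.** We write $|\cdot|$ for the Euclidean norm of a vector or tensor. The letter $C$ denotes universal constants that may change between lines. A log-concave $X$ is *rounded* if $|\mathbb EX|\le1$ and $I/4\preceq\mathrm{Cov}(X)\preceq I$.

For even $k$, let $\mathcal L_k$ be the set of fully symmetric order-$k$ tensors on $\mathbb R^d$ whose $d^{k/2}\times d^{k/2}$ flattening is positive semidefinite with trace one. It is compact and convex, and it contains $v^{\otimes k}$ for every unit $v$. For $L\in\mathcal L_k$ put $q_L(u)=\langle L,u^{\otimes k}\rangle$.

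### 4.1 Corrected Smoothed Score

We begin with the error in an average direction.

**Lemma 4 (Average error).** *Let $X\in\mathbb R^n$ be isotropic and log-concave, and let $\gamma\in(0,1)$. There is a $K_0$-dominated function $U$ of $X$, with $K_0=C\log^C(e/\gamma)$, such that $\mathbb E|X-U|^2\le\gamma^2n$.*

*Proof Sketch.* By (2), what $S_r$ misses is a conditional expectation of the posterior mean. As the smoothing radius decreases from $\infty$ to $r$, the posterior mean moves as a martingale driven by the posterior covariance. The contribution of eigenvalues below 3 is dominated, and we add it to $S_r$. Larger eigenvalues are rare by Guan's estimate.

### 4.2 Combining Blocks

The next lemma makes blocks of very different dimensions independent at small cost.

**Lemma 5 (Decoupling).** *Let $G_j\sim N(0,I_{n_j})$, $j=1,2,\dots,p$, have any joint law, and let $\eta\in(0,1)$. On an extension of the probability space there are independent $\tilde G_j\sim N(0,I_{n_j})$ with*

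$$\mathbb E|G_j-\tilde G_j|^2\le4\eta n_j+2(n_1+\dots+n_{j-1})\log(1/\eta).$$

*Proof Sketch.* Adding a little noise to each block bounds its mutual information with the later blocks. Talagrand's transport inequality converts this bound into a coupling.

Theorem 2 follows by applying Lemmas 4 and 5 to dyadic blocks in the eigenbasis of a worst-case weight matrix.

### 4.3 Learning the Features

Fix $\delta\in(0,1)$ and an even $k\ge2$, and let $K\ge1$ be as in Theorem 2. Put $M=(2K)^k(k-1)!!$. Our target is the following.

**Property 6 (Feature guarantees).** *For every unit $v$,*

$$\mathbb E\langle v,X-\hat\psi(X)\rangle^2\le70\delta^2\qquad\text{and}\qquad\mathbb E\langle v,\hat\psi(X)\rangle^k\le70M.$$

Let $\Theta=\mathcal L_2\times\mathcal L_k$. For $\theta=(W,L)\in\Theta$ define

$$g(x,u)=\left(\frac{(x-u)^{\otimes2}}{\delta^2},\frac{u^{\otimes k}}M\right),\qquad \langle\theta,g(x,u)\rangle=\frac{q_W(x-u)}{\delta^2}+\frac{q_L(u)}M .$$

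This payoff is convex in $u$ (Lemma 11). Let $D=8K^2d/\delta$. Let $\psi_\theta(x)$ be a minimizer of the payoff over $|u|\le D$, computed to additive error 1 by a fixed deterministic solver.

> **Algorithm 1: Feature Learning**
>
> **Input parameters:** $\delta$, $k$, and unlabeled samples of a rounded $X$.
>
> 1. Set $\Lambda=(C_1D/\delta)^k$ for a large constant $C_1$, $T=\lceil36\Lambda^2\rceil$ and $\kappa=1/(\Lambda\sqrt T)$. Pick any $\theta_1\in\Theta$.
> 2. For $t=1,\dots,T$, draw a fresh sample $x_t$ and compute $g_t=g(x_t,\psi_{\theta_t}(x_t))$. Let $\theta_{t+1}$ be the Euclidean projection of $\theta_t+\kappa g_t$ onto $\Theta$.
> 3. Return the map $\hat\psi=\frac1T\sum_t\psi_{\theta_t}$.

**Lemma 7 (Feature Learning).** *If $X$ is rounded, the output of Algorithm 1 satisfies Property 6 with probability at least $9/10$. The algorithm runs, and $\hat\psi$ can be evaluated, in time $(2Kd/\delta)^{O(k)}$.*

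*Proof Sketch.* Against every $\theta$, the response $\psi_\theta$ does nearly as well as the map from Theorem 2, which pays $O(1)$. Step 2 is online gradient ascent, so no fixed $\theta$ earns much more against the average response.

### 4.4 Polynomial Approximation

From now on we use the parameters

$$\omega=\frac{42m^{3/2}}\varepsilon,\qquad\delta=\frac{\varepsilon}{27\omega\sqrt m},\qquad k=2\lceil128\,\omega^2K^2\rceil, \tag{3}$$

where $K$ is the value in Theorem 2 for this $\delta$.

**Lemma 8 (Approximation).** *Let $X$ be rounded, and let $\hat\psi$ satisfy Property 6 with the parameters (3). For every $f\in\mathcal C_m$ there is a polynomial $p$ of degree less than $k$ with $\mathbb E|f(X)-p(\hat\psi(X))|\le\varepsilon$.*

*Proof Sketch.* Convolve $f$ with a band-limited kernel, replace $X$ by $\hat\psi(X)$, and take a Taylor polynomial. Each step costs $\varepsilon/3$.

### 4.5 The Full Learner

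> **Algorithm 2: Agnostic Learning**
>
> **Input parameters:** $m$, $\varepsilon$, and samples of $(X,Y)$. Each step uses fresh samples.
>
> 1. Use the empirical mean and covariance to find an affine change of variables that rounds $X$.
> 2. Run Algorithm 1 with the parameters (3) to obtain $\hat\psi$.
> 3. Draw $C\binom{d+k}k/\varepsilon^2$ labeled samples. Find the polynomial $\hat p$ of degree less than $k$ that minimizes $\sum_i|y_i-\hat p(\hat\psi(x_i))|$.
> 4. Return $h(x)=\mathrm{sign}(\hat p(\hat\psi(x))-t)$, with $t\in[-1,1]$ chosen to minimize the error on the samples of Step 3.

Steps 3 and 4 are the regression of Kalai et al. (2008). Theorem 1 follows by repeating Algorithm 2 and keeping the best classifier on a validation sample.

## Appendix A. Definitions and Known Results

A random vector is *isotropic* if it has mean zero and identity covariance. Affine images of log-concave laws are log-concave, as are their restrictions to convex sets. A univariate log-concave law with variance $\sigma^2$ has density at most $1/\sigma$ and fourth central moment at most $C\sigma^4$ (Lovász and Vempala, 2007).

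**Lemma 9 (Domination).** *Let $U$ be $K$-dominated.*

1. *Every conditional expectation of $U$ is $K$-dominated.*
2. *If $U'$ is $K'$-dominated, with any joint law, then $U+U'$ is $(K+K')$-dominated.*
3. *If $A$ is a linear map of operator norm at most 1, then $AU$ is $K$-dominated.*
4. *Using $U$ and independent randomness, one can generate a standard Gaussian $G$ with $K\,\mathbb E[G\mid U]=U$.*

*Proof.* Part 1 is Jensen's inequality. For part 2, let $\lambda=K/(K+K')$ and use

$$\varphi(U+U')\le\lambda\varphi(U/\lambda)+(1-\lambda)\varphi(U'/(1-\lambda)).$$

For part 3, $AG$ is a conditional expectation of the standard Gaussian $AG+(I-AA^\top)^{1/2}G'$, where $G'$ is an independent standard Gaussian. Part 4 is Strassen's (1965) theorem that laws in convex order admit a martingale coupling. ∎

We use the following results on stochastic localization. Parts 1 and 2 are standard. Part 3 is Guan's (2024) estimate, as stated and extended by Klartag and Lehec (2025).

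**Fact 10.** *Let $X\in\mathbb R^n$ be isotropic, log-concave and compactly supported, and let $B$ be an independent Brownian motion. Put $V_t=tX+B_t$, $a_t=\mathbb E[X\mid V_t]$ and $A_t=\mathrm{Cov}(X\mid V_t)$.*

1. *$a_t=\int_0^tA_s\,d\tilde B_s$, where $\tilde B$ is a Brownian motion in the filtration of $V$.*
2. *$0\preceq A_t\preceq I/t$.*
3. *There are universal constants $C,\alpha>0$ such that, for all $t>0$, the eigenvalues of $A_t$ satisfy*

$$\sum_{i=1}^n\Pr[\lambda_i(A_t)\ge3]\le Cn\exp(-t^{-\alpha}).$$

We also use Talagrand's (1996) inequality: every law $\nu$ on $\mathbb R^n$ satisfies $W_2^2(\nu,N(0,I))\le2\,\mathrm{KL}(\nu\,\|\,N(0,I))$.

## Appendix B. Subgaussian Approximation

### B.1 Proof of Lemma 4

First suppose that $X$ is compactly supported. Fix $r\ge1$ and let $\tau=1/r^2$. In Fact 10, the pair $(X,V_\tau/\tau)$ has the law of $(X,X_r)$. By (2), $S_r(X)$ is $r$-dominated and

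$$X=S_r(X)+\mathbb E[a_\tau\mid X].$$

Let $\Gamma_t$ be $A_t$ with its eigenvalues of size at least 3 replaced by zero. Write $a_\tau=N_1+N_2$, where

$$N_1=\int_0^\tau\Gamma_t\,d\tilde B_t,\qquad N_2=\int_0^\tau(A_t-\Gamma_t)\,d\tilde B_t .$$

Take a Brownian motion $B'$ independent of $(X,B)$, and put $N_1'=\int_0^\tau(9I-\Gamma_t^2)^{1/2}dB'_t$. By Lévy's characterization, $N_1+N_1'\sim N(0,9\tau I)$. Given the path of $V$, the vector $N_1$ is fixed and $N_1'$ has mean zero. So $N_1$ is $(3/r)$-dominated. By Lemma 9,

$$U:=S_r(X)+\mathbb E[N_1\mid X]$$

is $(r+3/r)$-dominated, and hence $4r$-dominated.

The error is $X-U=\mathbb E[N_2\mid X]$. Jensen's inequality, the Itô isometry and Fact 10 give

$$
\begin{aligned}
\mathbb E|X-U|^2&\le\int_0^\tau\mathbb E\sum_i\lambda_i(A_t)^2\,\mathbf 1\{\lambda_i(A_t)\ge3\}\,dt\\
&\le Cn\int_0^\tau t^{-2}e^{-t^{-\alpha}}dt
=Cn\int_{r^2}^\infty e^{-u^\alpha}du\le C'n\,e^{-r^{2\alpha}/2}.
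\end{aligned}
$$

For $r=(C\log(e/\gamma))^{1/(2\alpha)}$ with $C$ large, this is at most $\gamma^2n/4$.

For general $X$, condition on a large ball and put the result in isotropic position. These laws converge to that of $X$ in $W_2$ as the ball grows. So $X$ can be coupled with a compactly supported isotropic log-concave $X'$ such that $\mathbb E|X-X'|^2\le\gamma^2n/4$. Let $U'$ be the vector constructed above for $X'$, and put $U=\mathbb E[U'\mid X]$. Then $U$ is $4r$-dominated, and $\mathbb E|X-U|^2\le\mathbb E|X-U'|^2\le\gamma^2n$. ∎

### B.2 Proof of Lemma 5

Let $H_j=\sqrt{1-\eta}\,G_j+\sqrt\eta\,Z_j$, with fresh independent standard Gaussians $Z_j$. Each $H_j$ is a standard Gaussian, and $\mathbb E|H_j-G_j|^2\le2\eta n_j$.

Write $n_{<j}=n_1+\dots+n_{j-1}$. Given $G_{<j}$, the vectors $H_j$ and $H_{<j}$ are independent. Data processing therefore bounds their mutual information in terms of differential entropies:

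$$\mathrm I(H_j;H_{<j})\le \mathrm I(G_{<j};H_{<j})=\mathrm h(H_{<j})-\mathrm h(\sqrt\eta\,Z_{<j})\le\frac{n_{<j}}2\log\frac1\eta .$$

The last step holds because every coordinate of $H_{<j}$ has variance 1.

The left side is the expected KL divergence of the conditional law of $H_j$ given $H_{<j}$ from $N(0,I)$. This conditional law has a density. Let $\tilde G_j$ be the image of $H_j$ under the optimal transport map from it to $N(0,I)$, chosen measurably in $H_{<j}$. Talagrand's inequality gives

$$\mathbb E|H_j-\tilde G_j|^2\le n_{<j}\log(1/\eta).$$

By construction, $\tilde G_j$ is a standard Gaussian independent of $H_{<j}$, and $\tilde G_{<j}$ is a function of $H_{<j}$. So the $\tilde G_j$ are independent. The bound now follows from $|a+b|^2\le2|a|^2+2|b|^2$. ∎

### B.3 Proof of Theorem 2

Let $\gamma=\delta/4$, and let $K_0\ge1$ be given by Lemma 4. Set

$$\eta=\frac{\gamma^2}{8K_0^2},\qquad J=\left\lceil\log_2\frac{\log(1/\eta)}\eta\right\rceil,\qquad K=JK_0 .$$

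Then $K\le C\log^C(e/\delta)$.

**A fixed weight matrix.** Fix $W\succeq0$ with trace one. We construct a $K$-dominated $\psi(X)$ with

$$\mathbb E\,(X-\psi(X))^\top W(X-\psi(X))\le\delta^2/2. \tag{4}$$

Rotate so that $W=\mathrm{diag}(w_1,\dots,w_d)$ with $w_1\ge\dots\ge w_d$. For $0\le j\le\log_2d$, let $X^{(j)}$ consist of the coordinates $i\le d$ with $2^j\le i<2^{j+1}$. Each block is isotropic and log-concave, and has dimension at most $2^j$.

Lemma 4 gives $K_0$-dominated functions $U_j$ of $X^{(j)}$ with $\mathbb E|X^{(j)}-U_j|^2\le\gamma^22^j$. By Lemma 9(4), we can generate standard Gaussians $G_j$ with $K_0\,\mathbb E[G_j\mid X]=U_j$.

Group the indices $j$ by their residue modulo $J$, and apply Lemma 5 within each group in increasing order of $j$. The blocks preceding $j$ in its group have total dimension at most $2^{j-J+1}$. Hence

$$\mathbb E|G_j-\tilde G_j|^2\le\big(4\eta+4\cdot2^{-J}\log(1/\eta)\big)2^j\le8\eta\,2^j=\gamma^22^j/K_0^2 .$$

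Define $\psi(X)$ by letting its $j$-th block be $\psi^{(j)}=K_0\,\mathbb E[\tilde G_j\mid X]$.

Within a group, the $\tilde G_j$ together form a standard Gaussian. So the part of $\psi(X)$ belonging to one group, padded with zeros, is $K_0$-dominated. There are at most $J$ groups, so $\psi(X)$ is $K$-dominated by Lemma 9(2).

Jensen's inequality gives $\mathbb E|U_j-\psi^{(j)}|^2\le\gamma^22^j$, and so $\mathbb E|X^{(j)}-\psi^{(j)}|^2\le4\gamma^22^j$. Since the weights decrease,

$$2^jw_{2^j}\le2\sum_{2^{j-1}<i\le2^j}w_i .$$

The left side of (4) is therefore at most $4\gamma^2\sum_j2^jw_{2^j}\le8\gamma^2=\delta^2/2$.

**All directions.** The maps $\psi$ for which $\psi(X)$ is $K$-dominated form a convex subset of $L^2$. The left side of (4) is convex and continuous in $\psi$. It is linear in $W$, which ranges over the compact convex set $\mathcal L_2$. By Sion's (1958) minimax theorem, $\inf_\psi\max_W$ of this quantity is at most $\delta^2/2$. So a single $\psi$ makes it at most $\delta^2$ for all $W$. Taking $W=vv^\top$ proves the theorem. ∎

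## Appendix C. Feature Learning

**Lemma 11.** *Let $L\in\mathcal L_k$. Then $|L|\le1$, the function $q_L$ is convex, and $0\le q_L(u)\le|u|^k$. If $U$ is $K$-dominated, then $\mathbb Eq_L(U)\le K^k(k-1)!!$.*

*Proof.* View $L$ as a positive semidefinite matrix of trace one. Its Frobenius and operator norms are at most 1, and $q_L(u)=(u^{\otimes k/2})^\top Lu^{\otimes k/2}$. This gives the bounds on $|L|$ and $q_L$.

By symmetry of $L$, the second derivative of $q_L$ at $u$ in direction $z$ is $k(k-1)\,b^\top Lb\ge0$, where $b=z\otimes u^{\otimes(k/2-1)}$. So $q_L$ is convex, and $\mathbb Eq_L(U)\le K^k\,\mathbb Eq_L(G)$. By Wick's formula, $\mathbb Eq_L(G)$ is a sum over $(k-1)!!$ pairings. By symmetry, each pairing contributes the trace of $L$, which is 1. ∎

**Proof of Lemma 7.**

*A comparison map.* Write $X=\mu+\Sigma^{1/2}X_0$ with $X_0$ isotropic. Let $\psi$ be given by Theorem 2 for $X_0$, and put $\psi^*(X)=\mu+\Sigma^{1/2}\psi(X_0)$. Since $\Sigma\preceq I$, we have $\mathbb Eq_W(X-\psi^*(X))\le\delta^2$ for every $W\in\mathcal L_2$.

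For every even $l$ and every $L\in\mathcal L_l$, convexity and Lemmas 9(3) and 11 give

$$\mathbb Eq_L(\psi^*(X))\le2^{l-1}\big(1+K^l(l-1)!!\big)\le(2K)^l(l-1)!! .$$

Taking $l=4$ and coordinate directions yields $\mathbb E|\psi^*(X)|^4\le48K^4d^2$.

Let $\psi^\circ=\psi^*\mathbf 1\{|\psi^*|\le D\}$. Then

$$\mathbb E|\psi^*(X)-\psi^\circ(X)|^2\le48K^4d^2/D^2\le\delta^2.$$

It follows that $\mathbb Eq_W(X-\psi^\circ(X))\le4\delta^2$. Also $\mathbb Eq_L(\psi^\circ(X))\le M$ for $L\in\mathcal L_k$, because $q_L\ge0=q_L(0)$. Since $\psi^\circ(x)$ is feasible in the program that defines $\psi_\theta(x)$,

$$\mathbb E\langle\theta,g(X,\psi_\theta(X))\rangle\le4+1+1=6\qquad\text{for every }\theta\in\Theta. \tag{5}$$

*Regret.* We follow the analysis of Zinkevich (2003). For $|u|\le D$ we have $|g(x,u)|^2\le8(|x|^4+D^4)/\delta^4+D^{2k}$. Since $\mathbb E|X|^4\le Cd^2$, a large enough $C_1$ ensures $\mathbb E|g_t|^2\le\Lambda^2$.

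Every $\theta\in\Theta$ has $|\theta|\le\sqrt2$. Projection onto $\Theta$ does not increase the distance to $\theta$, so

$$|\theta_{t+1}-\theta|^2\le|\theta_t-\theta|^2-2\kappa\langle\theta-\theta_t,g_t\rangle+\kappa^2|g_t|^2 .$$

Summing over $t$ gives

$$\max_{\theta\in\Theta}\sum_t\langle\theta,g_t\rangle\le\sum_t\langle\theta_t,g_t\rangle+\frac4\kappa+\frac\kappa2\sum_t|g_t|^2 .$$

The sample $x_t$ is independent of $\theta_t$. By (5), the right side has expectation at most $6T+4.5\Lambda\sqrt T$.

*Passing to the population.* Let $\bar g_t=\mathbb E[g_t\mid x_1,\dots,x_{t-1}]$. The vectors $g_t-\bar g_t$ are martingale differences, so $\mathbb E|\sum_t(g_t-\bar g_t)|\le\Lambda\sqrt T$. Therefore

$$\mathbb E\max_{\theta\in\Theta}\frac1T\sum_t\langle\theta,\bar g_t\rangle\le6+\frac{(4.5+\sqrt2)\Lambda}{\sqrt T}\le7 .$$

The maximum is nonnegative, so it is at most 70 with probability at least $9/10$. On that event, convexity of the payoff in $u$ gives

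$$\mathbb E_X\langle\theta,g(X,\hat\psi(X))\rangle\le\frac1T\sum_t\langle\theta,\bar g_t\rangle\le70\qquad\text{for all }\theta\in\Theta.$$

Taking $\theta=(v^{\otimes2},v^{\otimes k})$ gives Property 6.

*Running time.* There are $T=(2Kd/\delta)^{O(k)}$ rounds. Each minimizes an explicit convex polynomial over a ball and solves a semidefinite program of size $d^{O(k)}$. Evaluating $\hat\psi$ takes $T$ minimizations of the first kind.

The projections need not be exact. A point of $\Theta$ within distance $c\kappa$ of the projection adds $O(c)$ to the average regret. For a small constant $c$, this is absorbed by the slack in $4.5+\sqrt2<6$. ∎

## Appendix D. Polynomial Approximation

**Proof of Lemma 8.** We use Fourier mollification, as in Diakonikolas et al. (2010). Discard any constant halfspaces in $f$. Let $\Pi$ have $m'\le m$ orthonormal rows that span the remaining normal vectors, so that $f(x)=F(\Pi x)$.

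Let $\xi\in\mathbb R^{m'}$ have independent coordinates with density

$$\frac3{8\pi}\left(\frac{\sin(t/4)}{t/4}\right)^4 .$$

This density has mean zero and variance 12, and its Fourier transform is supported in $[-1,1]$. Put $\rho=\varepsilon/(42m)$ and $H(z)=\mathbb EF(z+\rho\xi)$.

Then $|H|\le1$, and the Fourier transform of $H$ is supported in the ball of radius $\sqrt m/\rho=\omega$. Bernstein's inequality for band-limited functions says that every $j$-th derivative of $H$ along a unit direction is at most $\omega^j$ in absolute value.

*Mollification.* Consider one halfspace, with unit normal $v$. Given $\xi$, adding $\rho\xi$ to $\Pi X$ changes its value only if $\langle v,X\rangle$ lies in a certain interval of length $\rho|\langle\Pi v,\xi\rangle|$. Because $X$ is rounded, $\langle v,X\rangle$ has density at most 2. A union bound over the halfspaces gives

$$\mathbb E|F(\Pi X)-H(\Pi X)|\le2m\cdot2\rho\sqrt{12}\le\varepsilon/3 .$$

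*Replacing $X$ by its features.* The function $H$ is $\omega$-Lipschitz. Applying Property 6 to the rows of $\Pi$,

$$\mathbb E|H(\Pi X)-H(\Pi\hat\psi(X))|\le\omega\sqrt{70m}\,\delta\le\varepsilon/3 .$$

*Taylor expansion.* Let $p_0$ be the Taylor polynomial of $H$ at 0 of degree $k-1$. Then $|H(z)-p_0(z)|\le(\omega|z|)^k/k!$. For an independent $G\sim N(0,I_{m'})$, Property 6 gives

$$\mathbb E|\Pi\hat\psi(X)|^k=\frac{\mathbb E\langle\Pi^\top G,\hat\psi(X)\rangle^k}{(k-1)!!}\le70(2K)^k\,\mathbb E|G|^k\le70(2K)^k(2k)^{k/2}.$$

The last step uses $\mathbb E|G|^k=m'(m'+2)\cdots(m'+k-2)$ and $k\ge m$. Since $k!\ge(k/e)^k$ and $\sqrt k\ge16\omega K$,

$$\mathbb E|H(\Pi\hat\psi(X))-p_0(\Pi\hat\psi(X))|\le70\left(\frac{2\sqrt2\,e\,\omega K}{\sqrt k}\right)^k\le70\cdot2^{-k}\le\varepsilon/3 .$$

The polynomial $p(u)=p_0(\Pi u)$ has the required properties. ∎

## Appendix E. The Full Learner

**Proof of Theorem 1.**

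*Rounding.* Almost surely, $d+1$ samples span the affine hull of the support of $X$. We work in this hull; if it is a single point, the problem is trivial. Let $\mu$ and $\Sigma$ be the mean and covariance of $X$. By Chebyshev's inequality and the fourth-moment bound in Appendix A, $\mathrm{poly}(d)$ samples give empirical estimates with

$$\hat\Sigma/2\preceq\Sigma\preceq2\hat\Sigma,\qquad|\Sigma^{-1/2}(\hat\mu-\mu)|\le1$$

with probability $9/10$. On this event, $(2\hat\Sigma)^{-1/2}(X-\hat\mu)$ is rounded. The change of variables does not affect $\mathrm{opt}$.

By Lemma 7, with probability at least $0.81$ the rounding succeeds and Property 6 holds. Condition on the outcomes of Steps 1 and 2 in this event.

*Regression.* Choose $f\in\mathcal C_m$ with error at most $\mathrm{opt}+\varepsilon$. By Lemma 8, some polynomial $p$ of degree less than $k$ satisfies

$$\mathbb E|Y-p(\hat\psi(X))|\le2\,\mathrm{opt}+3\varepsilon .$$

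The empirical $L_1$ loss of $\hat p$ is at most that of $p$.

For $y\in\{\pm1\}$, $a\in\mathbb R$ and $t$ uniform in $[-1,1]$, we have $\Pr[\mathrm{sign}(a-t)\ne y]\le|a-y|/2$. So the empirical error of $h$ is at most half the empirical loss of $\hat p$. Its expectation is thus at most $\mathrm{opt}+3\varepsilon/2$.

The map $\hat\psi$ is independent of the samples in Step 3, and polynomial thresholds in $\hat\psi(x)$ of degree less than $k$ have VC dimension at most $\binom{d+k}k$. The standard VC bound then gives expected generalization error at most $\varepsilon/2$. Hence the expected true error of $h$ is at most $\mathrm{opt}+2\varepsilon$.

*Confidence.* The class $\mathcal C_m$ contains the constants, so $\mathrm{opt}\le1/2$. By Markov's inequality, $h$ has error at most $\mathrm{opt}+3\varepsilon$ with conditional probability at least

$$\frac{\varepsilon}{\mathrm{opt}+3\varepsilon}\ge\frac\varepsilon2 .$$

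One run of Algorithm 2 therefore achieves this error with probability at least $\varepsilon/3$.

Perform $R=\lceil(3/\varepsilon)\log(2/\beta)\rceil$ independent runs. Keep the classifier with the least error on $C\log(R/\beta)/\varepsilon^2$ fresh samples. By Hoeffding's inequality and a union bound, it has error at most $\mathrm{opt}+4\varepsilon$ with probability $1-\beta$. Replacing $\varepsilon$ by $\varepsilon/4$ gives the stated accuracy.

*Complexity.* By (3), $\delta=\Theta(\varepsilon^2/m^2)$. Hence $K\le C\log^C(em/\varepsilon)$ and $k=O(m^3K^2/\varepsilon^2)$. Step 3 is a linear program. By Lemma 7, one run, or one evaluation of a classifier, costs $(dm/\varepsilon)^{O(k)}$. For $d\ge2$ this is $d^{O(k\log(em/\varepsilon))}$. The repetitions and validation multiply the cost by $\mathrm{poly}(1/\varepsilon)\log^2(e/\beta)$, which gives the claimed bound. ∎
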